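\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\In}{\mathrm{In}}

\begin{document}
\title{\bf Sharp Pisier Inequalities for Random Permutations and Random Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Banach space valued functions of a uniform random permutation. On the discrete cube, Pisier's inequality bounds the fluctuation of a function by a Rademacher sum of its partial derivatives. Its constant has order $\log n$ in the worst case and is bounded exactly when the target space has finite cotype. One might expect the same behavior on the symmetric group, with transpositions in place of coordinate flips. We show that the worst-case constant instead has exact order $n^{1/6}(\log n)^{-1/3}$, and that this order is attained in every space without finite cotype. The upper bound comes from an identity in which a random set of positions is reshuffled while the others stay fixed. The same identity gives a dimension-free inequality for spaces of cotype $6$, Banach lattices of finite cotype and Schatten classes of finite exponent. We also treat random $k$-subsets of an $n$-set, $k\le n/2$. There the constant is bounded exactly under finite cotype, and otherwise has order $\sqrt{\log(ek)}$.
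\end{abstract}

\section{Introduction}

We determine the order of the best constant in Pisier's inequality on the symmetric group. The classical inequality concerns a function $f$ from $\{-1,1\}^n$ to a Banach space $X$. It states that
\begin{equation}\label{cube}
\E\|f-\E f\|^p\le K^p\,\E\Big\|\sum_{i=1}^n\delta_i\,\partial_i f\Big\|^p,
\end{equation}
where the $\partial_i$ are discrete partial derivatives and the $\delta_i$ are independent fair signs. This is the basic Poincar\'e inequality for vector-valued functions of independent bits. Permutations are among the simplest random objects that lack independence, and their scalar concentration properties closely resemble those of product spaces. We show that the resemblance breaks down, by a power of $n$, for general vector-valued functions. We begin with what is known.

Pisier (1986) proved \eqref{cube} with $K=O(\log n)$ for every $X$, and Talagrand (1993) showed that this order is sharp. Dimension-free bounds under martingale assumptions on $X$ were given by Naor and Schechtman (2002) and Hyt\"onen and Naor (2013). Ivanisvili, van Handel and Volberg (2020) proved that $K$ is bounded if and only if $X$ has finite cotype, and they pointed to extensions beyond the cube. Later work includes Gordin (2024) on the biased cube and Fu and Gao (2026) on more general products. All of these results concern product measures.

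Less is known for permutations. Khot and Naor (2006) and Cordero-Erausquin and Eskenazis (2024) give Poincar\'e and logarithmic Sobolev inequalities on the symmetric group for targets of martingale type $2$. Their right-hand sides involve the norms of the individual differences rather than a Rademacher sum. The closest work may be a concentration inequality on the symmetric group announced in talks by Gordin, jointly with van Handel, of which we have not seen a written account. To our knowledge, the order of the constant corresponding to \eqref{cube} has remained open.

Our upper bounds follow the plan of Ivanisvili et al.\ (2020): interpolate between $f$ and $\E f$, and write the derivative as a random linear combination of differences of $f$. For permutations the coefficients are quadratic in the underlying Bernoulli variables. The quadratic part turns out to be a real obstruction, and an $\ell_\infty$-valued radial function, of the kind used by Talagrand (1993), shows that we estimate it sharply.

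Section~\ref{perm} presents the reshuffling identity and the results for permutations. Section~\ref{slice} treats random subsets, and Section~\ref{concl} says what remains open. The Supplementary Material, which follows the references, contains the proofs.

\section{Pisier's Inequality for a Random Permutation}\label{perm}

We first fix notation. Let $n\ge2$, $[n]=\{1,\dots,n\}$ and $1\le p<\infty$. Let $\pi$ be uniform on the symmetric group $S_n$, and let $X$ be a real Banach space. The letters $\delta_i,\delta'_j,\delta_{ij}$ always denote independent fair signs. For $f:S_n\to X$ put $\partial_{ij}f(\pi)=f(\pi)-f(\pi\,(i\,j))$ and
\[
\|f\|_p=\big(\E\|f(\pi)\|^p\big)^{1/p},\qquad
\|\nabla f\|_p=\frac1{\sqrt n}\Big(\E\Big\|\sum_{i<j}\delta_{ij}\,\partial_{ij}f(\pi)\Big\|^p\Big)^{1/p}.
\]
A Banach space has \emph{cotype} $q\in[2,\infty)$ if $(\sum_i\|y_i\|^q)^{1/q}\le c_q\,\E\|\sum_i\delta_iy_i\|$ for some $c_q$ and all finite families $(y_i)$. It then has every larger cotype as well.

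\begin{definition}
The Pisier constant $K_p(n;X)$ is the least $K$ such that $\|f-\E f\|_p\le K\|\nabla f\|_p$ for all $f:S_n\to X$.
\end{definition}

The factor $n^{-1/2}$ is the natural normalization. With it, the spectral gap found by Diaconis and Shahshahani (1981) reads $K_2(n;\mathbb R)=1/\sqrt2$ for every $n$.

\subsection{Reshuffling a Random Set of Positions}

For $A\subseteq[n]$, let $S_A$ be the group of permutations that fix every point outside $A$. Define
\[
J_Af(\pi)=\frac1{|A|!}\sum_{\sigma\in S_A}f(\pi\sigma),\qquad
\Cut_A=\sum_{i\notin A,\ j\in A}\partial_{ij}f,\qquad
\In_A=\sum_{i<j,\ i,j\in A}\partial_{ij}f .
\]
Thus $J_A$ keeps the entries outside $A$ and redraws the others from their conditional law. We choose $A$ by independent Bernoulli indicators. Page, Quintana and Dahl (2022) use a step of this form for random partitions and show that it preserves the marginal law. We need the same property, which is immediate for permutations.

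\begin{proposition}\label{identity}
For $\eps\in(0,1)$, let $A$ contain each element of $[n]$ independently with probability $\eps$, and let $c(\eps)$ be any real number. Then
\begin{equation}\label{id}
f-\E f=\int_0^1\E_A\left[\frac{|A|}{|A|+1}\,J_A\big(\Cut_A-c(\eps)\In_A\big)\right]\frac{d\eps}{n\eps(1-\eps)}.
\end{equation}
\end{proposition}
\begin{proof}
See Section~\ref{p1}.
\end{proof}

The number $c(\eps)$ is free because $J_A\In_A=0$. The choice $c(\eps)=2(1-\eps)/\eps$ gives every $\partial_{ij}f$ a coefficient of mean zero, but it puts heavy weight on the few pairs inside $A$. When $\eps$ is small it is better to take $c(\eps)=0$. The exponents below are set by the point at which we switch between these two choices.

\subsection{Order of the Constant in Arbitrary Spaces}

The following is our main result.

\begin{proposition}\label{main}
There are universal constants $c,C>0$ such that the following hold for all $n\ge2$ and $1\le p<\infty$.
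\begin{itemize}
\item[(a)] For every Banach space $X$,
\[
K_p(n;X)\le C\,\frac{n^{1/6}}{(\log n)^{1/3}}.
\]
\item[(b)] If $X$ does not have finite cotype, then
\[
K_p(n;X)\ge \frac{c}{\sqrt p}\,\frac{n^{1/6}}{(\log n)^{1/3}}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
See Section~\ref{p2}.
\end{proof}

In particular, Pisier's inequality does not hold on $S_n$ with any power of $\log n$.

\subsection{Toy Example to Illustrate the Exponent}

Let $|\tau|$ be the least number of transpositions whose product is $\tau$, which equals $n$ minus the number of cycles of $\tau$. Suppose $\tau$ is a single cycle on a set $A$ of size $m$. Table~\ref{toy} shows how one more transposition changes $|\tau|$.

\begin{table}[ht]
\centering
\caption{Effect of a transposition on a single cycle with support $A$.}\label{toy}
\begin{tabular}{lcc}
\toprule
Position of $i,j$ & Number of pairs & $|\tau\,(i\,j)|-|\tau|$\\
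\midrule
both outside $A$ & $\binom{n-m}2$ & $+1$\\
exactly one in $A$ & $m(n-m)$ & $+1$\\
both in $A$ & $\binom m2$ & $-1$\\
\bottomrule
\end{tabular}
\end{table}

The first two rows agree. The signed sum of all the increments is therefore $\sum_{i<j}\delta_{ij}$, which has order $n$, minus twice the sum of the signs inside $A$. Even for the worst $A$, the second sum is typically $O(m^{3/2}\sqrt{\log n})$. So the choice of $A$ has no effect on the order until $m$ reaches $n^{2/3}(\log n)^{-1/3}$. Dividing this radius by the normalized gradient $n/\sqrt n$ gives the rate in Proposition~\ref{main}.

\subsection{Spaces of Finite Cotype}

Finite cotype lowers the exponent, and in the following classical spaces the dependence on $n$ disappears. We write $\mathcal C_q$ for the Schatten class of exponent $q$.

\begin{proposition}\label{cotype}
Let $1\le p<\infty$.
\begin{itemize}
\item[(a)] If $X$ has cotype $q\in[6,\infty)$, then $K_p(n;X)\le C(X,p,q)\,n^{(q-6)/(6q-4)}$. In particular, $\sup_nK_p(n;X)<\infty$ whenever $X$ has cotype $6$.
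\item[(b)] If $X$ is a Banach lattice of finite cotype, or $X=\mathcal C_q$ with $1\le q<\infty$, then $\sup_nK_p(n;X)<\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
See Section~\ref{p3}.
\end{proof}

Part (a) covers spaces such as $L_1$ and the trace class, which have no nontrivial type and so lie outside the martingale type results cited above. Propositions~\ref{main} and~\ref{cotype} together characterize finite cotype.

\begin{corollary}
Fix $p$. A Banach space $X$ has finite cotype if and only if $K_p(n;X)=O(n^{\gamma})$ for some $\gamma<1/6$.
\end{corollary}
\begin{proof}
Since $(q-6)/(6q-4)<1/6$, one direction is Proposition~\ref{cotype}(a). The other is Proposition~\ref{main}(b).
\end{proof}

\section{Application to Random Subsets}\label{slice}

Let $1\le k\le n/2$, and let $x=\pi([k])$, a uniform $k$-subset of $[n]$. For a function $f$ of $x$, regarded as a function of $\pi$, the gradient becomes
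\[
\|\nabla f\|_p=\frac1{\sqrt n}\Big(\E\Big\|\sum_{i\in x,\ j\notin x}\delta_{ij}\big[f(x)-f\big((x\setminus\{i\})\cup\{j\}\big)\big]\Big\|^p\Big)^{1/p}.
\]
Let $K_p(n,k;X)$ be the Pisier constant for this class of functions. Here many swaps leave the distance from the starting set unchanged. They can be used for centering, so no quadratic term is needed and the answer is complete.

\begin{proposition}\label{subsets}
There are universal constants $c,C>0$ such that the following hold for all $1\le k\le n/2$ and $1\le p<\infty$.
\begin{itemize}
\item[(a)] For every $X$, we have $K_p(n,k;X)\le C\sqrt{\log(ek)}$.
\item[(b)] If $X$ has finite cotype, then $K_p(n,k;X)$ is bounded by a constant depending only on $X$ and $p$.
\item[(c)] If $X$ does not have finite cotype, then $K_p(n,k;X)\ge c\sqrt{\log(ek)/p}$.
\end{itemize}
\end{proposition}
\begin{proof}
See Section~\ref{p4}.
\end{proof}

\section{Conclusions}\label{concl}

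The worst-case Pisier constant has order $\log n$ on the cube, $\sqrt{\log(ek)}$ on $k$-subsets, and $n^{1/6}(\log n)^{-1/3}$ on the symmetric group. In each case every space without finite cotype attains the worst order. For subsets, as for the cube, finite cotype is equivalent to a dimension-free inequality.

We have not obtained such an equivalence for permutations. Finite cotype is necessary and cotype $6$ is sufficient, but we do not know whether the exponent in Proposition~\ref{cotype}(a) is sharp for $6<q<\infty$. By Proposition~\ref{cotype}(b), a space showing this could be neither a Banach lattice nor a Schatten class.

\section*{References}
\begingroup\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Aida, S. and Stroock, D. (1994), ``Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities,'' \emph{Math. Res. Lett.}, 1, 75--86.
\item Cordero-Erausquin, D. and Eskenazis, A. (2024), ``Discrete logarithmic Sobolev inequalities in Banach spaces,'' \emph{J. London Math. Soc.}, 109; arXiv:2304.03878.
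\item de la Pe\~na, V. H. and Gin\'e, E. (1999), \emph{Decoupling}, Springer.
\item Diaconis, P. and Shahshahani, M. (1981), ``Generating a random permutation with random transpositions,'' \emph{Z. Wahrsch. Verw. Gebiete}, 57, 159--179.
\item Fu, J. and Gao, L. (2026), ``Dimension-free vector-valued $L_1$-Poincar\'e inequalities via the semigroup method,'' arXiv:2612.30314.
\item Gordin, M. (2024), ``Vector-valued concentration inequalities on the biased discrete cube,'' arXiv:2410.09607.
\item Hyt\"onen, T. and Naor, A. (2013), ``Pisier's inequality revisited,'' \emph{Studia Math.}, 215, 221--235.
\item Hyt\"onen, T., van Neerven, J., Veraar, M. and Weis, L. (2017), \emph{Analysis in Banach Spaces, Volume II}, Springer.
\item Ivanisvili, P., van Handel, R. and Volberg, A. (2020), ``Rademacher type and Enflo type coincide,'' \emph{Ann. of Math.}, 192, 665--678.
\item Junge, M. and Xu, Q. (2008), ``Noncommutative Burkholder/Rosenthal inequalities II: Applications,'' \emph{Israel J. Math.}, 167, 227--282.
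\item Khot, S. and Naor, A. (2006), ``Nonembeddability theorems via Fourier analysis,'' \emph{Math. Ann.}, 334, 821--852.
\item Maurey, B. and Pisier, G. (1976), ``S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach,'' \emph{Studia Math.}, 58, 45--90.
\item Naor, A. and Schechtman, G. (2002), ``Remarks on non linear type and Pisier's inequality,'' \emph{J. Reine Angew. Math.}, 552, 213--236.
\item Page, G. L., Quintana, F. A. and Dahl, D. B. (2022), ``Dependent modeling of temporal sequences of random partitions,'' \emph{J. Comput. Graph. Statist.}, 31; arXiv:1912.11542.
\item Pisier, G. (1986), ``Probabilistic methods in the geometry of Banach spaces,'' \emph{Lecture Notes in Math.}, 1206, 167--241.
\item Talagrand, M. (1993), ``Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem,'' \emph{Geom. Funct. Anal.}, 3, 295--314.
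\end{list}
\endgroup

\bigskip
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}
\appendix

\section{Auxiliary Results}

Below, $c$ and $C$ are universal constants whose values may change. A constant $C_*$ may also depend on the Banach space and on $p$ and $q$, but never on $n$, $k$ or the vectors. We use the following standard facts, which can be found in Chapters 6 and 7 of Hyt\"onen et al.\ (2017).
\begin{itemize}
\item[(F1)] Deleting terms from a Rademacher sum does not increase the moments of its norm. All these moments are equivalent, with constants depending only on the exponents (Kahane's inequality).
\item[(F2)] If $X$ has cotype $q$, then $L_p([0,1];X)$ has cotype $\max(p,q)$. The space $\mathcal C_q$ has cotype $\max(q,2)$.
\item[(F3)] (Maurey and Pisier, 1976.) Under finite cotype, $\E\|\sum g_iy_i\|\le C_*\E\|\sum\delta_iy_i\|$ for independent standard Gaussians $g_i$. A space without finite cotype contains a $2$-isomorphic copy of every $\ell_\infty^N$.
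\item[(F4)] In a Banach lattice of finite cotype, $\E\|\sum\delta_i\delta'_jy_{ij}\|\le C_*\E\|\sum\delta_{ij}y_{ij}\|$.
\end{itemize}

For a finite family $(y_e)$ and a set $I$ of indices, write $R(I)=\E\|\sum_{e\in I}\delta_ey_e\|$. If the space has cotype $q$ and $I_1,I_2,\dots$ are disjoint, then
\begin{equation}\label{disjoint}
\Big(\sum_rR(I_r)^q\Big)^{1/q}\le\E\Big(\sum_r\Big\|\sum_{e\in I_r}\delta_ey_e\Big\|^q\Big)^{1/q}\le c_q\,R\Big(\bigcup_rI_r\Big).
\end{equation}

\subsection{Sparse Signs}

A \emph{sign of density} $t\in(0,1]$ takes each of the values $\pm1$ with probability $t/2$ and is $0$ otherwise. The letters $\theta_i,\theta'_j$ denote independent signs of density $t$. The cotype bound in the next lemma is a special case of the contraction principle of Maurey and Pisier (1976).

\begin{lemma}\label{sparse}
Let $i$ range over at most $n$ indices and $j$ over $N\ge1$ indices.
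\begin{itemize}
\item[(a)] $\displaystyle \E\Big\|\sum_i\theta_i\sum_jy_{ij}\Big\|\le C\Big(1+\sqrt{\frac N{\log(e/t)}}\Big)\E\Big\|\sum_{i,j}\delta_{ij}y_{ij}\Big\|$.
\item[(b)] $\E\|\sum_i\theta_iy_i\|\le h(t)\,\E\|\sum_i\delta_iy_i\|$, where $h(t)=\min(1,nt)$. Under cotype $q$ one may instead take $h(t)=c_q(2t)^{1/q}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $S=\delta_1+\dots+\delta_N$. Breaking ties by an independent uniform variable, choose an event $F$ of probability $t$ on which $|S|$ is largest. Put $\theta=\operatorname{sgn}(S)1_F$, where $\operatorname{sgn}(0)$ is an independent fair sign. Then $\theta$ is a sign of density $t$. By symmetry and exchangeability,
\[
\E[\delta_j\mid\theta]=a\theta,\qquad a=N^{-1}\E\big[|S|\bigm|F\big].
\]
We always have $Na\ge\E|S|\ge\sqrt{N/3}$.

Suppose that $b=\lfloor\min\{N,\frac13\log(1/t)\}\rfloor$ is at least $1$. Split the $N$ signs into $b$ blocks, each of size at least $N/(2b)$. By the Paley--Zygmund inequality, a block sum is at least half the square root of the block size with probability at least $3/32>e^{-3}$. Hence $\Pr(S\ge\sqrt{Nb/8})\ge e^{-3b}\ge t$, and so $|S|\ge\sqrt{Nb/8}$ on $F$.

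In both cases $a^2\ge c\min\{1,\log(e/t)/N\}$. Use this coupling independently for each $i$, and apply Jensen's inequality given $(\theta_i)$.

(b) The bound $1$ is (F1). The bound $nt$ follows from the triangle inequality, since $\|y_l\|\le\E\|\sum_i\delta_iy_i\|$ for each $l$. For the last bound let $s=\lfloor1/t\rfloor\ge1/(2t)$. Form disjoint random sets $I_1,\dots,I_s$ by placing each index, independently of the other indices, in $I_r$ with probability $t$ for each $r$. Every $I_r$ has the law of the support of $(\theta_i)$. By \eqref{disjoint}, $s\,\E R(I_1)^q\le c_q^q(\E\|\sum_i\delta_iy_i\|)^q$, which gives the claim.
\end{proof}

\subsection{Quadratic Forms in Sparse Signs}

Let $x_{ij}=x_{ji}$, $i,j\in[n]$, be vectors with $x_{ii}=0$, and put
\[
R=\E\Big\|\sum_{i<j}\delta_{ij}x_{ij}\Big\|,\qquad V_t=\sum_{i,j}\theta_i\theta'_jx_{ij}.
\]
For $A,B\subseteq[n]$, the quantity $R(A\times B)$ uses independent signs on ordered pairs. By (F1) and the triangle inequality, $R(A\times B)\le2R$.

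\begin{lemma}\label{chaos}
Let $h$ be as in Lemma~\ref{sparse}(b).
\begin{itemize}
\item[(a)] Both $\E\|\sum_{i,j}\theta_ix_{ij}\|$ and $\E\|V_t\|$ are at most $Ch(t)\sqrt n\,R$.
\item[(b)] $\E\|V_t\|\le C\big(1+\sqrt{nt/\log(e/t)}\big)R$.
\item[(c)] Under cotype $q$, $\E\|V_t\|\le C_*\,n^{1/2-1/q}\,t^{1/2+1/q}R$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Condition on $\theta'$, or replace every $\theta'_j$ by $1$ for the first sum. Apply Lemma~\ref{sparse}(b) and then Lemma~\ref{sparse}(a) with density $1$.

(b) Condition on $\theta'$, and let $B$ be its support. Apply Lemma~\ref{sparse}(a) with $N=|B|$, and use $\E\sqrt{|B|}\le\sqrt{nt}$.

(c) We first show that, for fixed $A$ and nonempty $B$,
\begin{equation}\label{hadamard}
\E\Big\|\sum_{i\in A,\,j\in B}\delta_i\delta'_jx_{ij}\Big\|\le C_*|B|^{1/2-1/q}R(A\times B).
\end{equation}
Let $N$ be the power of two with $|B|\le N<2|B|$. Let $(H_{rj})_{r\le N,\,j\in B}$ consist of $|B|$ distinct columns of a Hadamard matrix of order $N$. With independent standard Gaussians $g_{ir}$, put
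\[
z_r=\sum_{i\in A,\,j\in B}g_{ir}H_{rj}\delta'_jx_{ij}.
\]
By Jensen's inequality, each $\E\|z_r\|$ is at least $\sqrt{2/\pi}$ times the left side of \eqref{hadamard}. The columns of $H$ are orthogonal, so the coefficients of the $x_{ij}$ in $\sum_r\delta_rz_r$ are independent centered Gaussians of variance $N$. Cotype and (F3) now give
\[
N^{1/q}\,\E\|z_1\|\le\E\Big(\sum_r\|z_r\|^q\Big)^{1/q}\le c_q\,\E\Big\|\sum_r\delta_rz_r\Big\|\le C_*\sqrt N\,R(A\times B).
\]
This proves \eqref{hadamard}.

Now let $A$ and $B$ be the supports of $\theta$ and $\theta'$. Take two independent systems $(I_r)$ and $(I'_{r'})$ as in the proof of Lemma~\ref{sparse}(b). The $s^2$ rectangles $I_r\times I'_{r'}$ are disjoint, and each has the law of $A\times B$. So \eqref{disjoint} gives $(\E R(A\times B)^q)^{1/q}\le2c_q(2t)^{2/q}R$. By \eqref{hadamard} and the Cauchy--Schwarz inequality,
\[
\E\|V_t\|\le C_*\big(\E|B|^{1-2/q}\big)^{1/2}\big(\E R(A\times B)^2\big)^{1/2}\le C_*(nt)^{1/2-1/q}\,t^{2/q}R.\qedhere
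\]
\end{proof}

\subsection{A Maximal Inequality}

\begin{lemma}\label{max}
Let $Z_\alpha$ be finitely many sums, where $Z_\alpha$ has at most $v_\alpha$ distinct terms taken from a common family of independent fair signs. Suppose that $u_\alpha\ge1$ and $\sum_\alpha e^{-u_\alpha}\le4$. Then $\Xi=\max_\alpha|Z_\alpha|/\sqrt{u_\alpha v_\alpha}$ satisfies $(\E\,\Xi^p)^{1/p}\le C\sqrt p$.
\end{lemma}
\begin{proof}
For $s\ge2$, Hoeffding's inequality gives $\Pr(\Xi>s)\le2\sum_\alpha e^{-s^2u_\alpha/2}\le8e^{-s^2/4}$. Integrate this tail bound.
\end{proof}

\section{Proofs of Propositions}

For the upper bounds we work in $Y=L_p(S_n;X)$. For every $n$ this is isometric to a subspace of $L_p([0,1];X)$, so constants $C_*$ for $Y$ do not depend on $n$. The maps $\rho(\sigma)f(\pi)=f(\pi\sigma)$ are isometries of $Y$ and satisfy $\rho(\sigma)\rho(\tau)=\rho(\sigma\tau)$. In particular, each $J_A$ is a contraction. We apply the lemmas to the vectors $x_{ij}=\partial_{ij}f\in Y$. By Jensen's inequality,
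\begin{equation}\label{R}
R=\E\Big\|\sum_{i<j}\delta_{ij}x_{ij}\Big\|_Y\le\sqrt n\,\|\nabla f\|_p.
\end{equation}

\subsection{Proof of Proposition \ref{identity}}\label{p1}

If $i,j\in A$, then $J_A\rho((i\,j))=J_A$. Hence $J_A\In_A=0$, and we may take $c(\eps)=0$.

Let $T_m$ be the average of $J_A$ over the sets of size $m$, so that $T_1f=f$ and $T_nf=\E f$. Let $|A|=m$ and $i\notin A$. The identity and the transpositions $(i\,j)$, $j\in A$, represent the cosets $S_A\tau$ in $S_{A\cup\{i\}}$. Therefore
\[
J_Af-J_{A\cup\{i\}}f=\frac1{m+1}J_A\sum_{j\in A}\partial_{ij}f.
\]
Averaging over $A$ and $i$ gives, for $1\le m\le n-1$,
\[
T_mf-T_{m+1}f=\frac{\E\big[J_A\Cut_A\bigm||A|=m\big]}{(m+1)(n-m)}.
\]
On the other hand, the beta integral gives
\[
\int_0^1\binom nm\eps^m(1-\eps)^{n-m}\frac{d\eps}{n\eps(1-\eps)}=\frac1{m(n-m)}.
\]
So the sets of size $m$ contribute exactly $T_mf-T_{m+1}f$ to \eqref{id}. Sets of size $0$ or $n$ have $\Cut_A=0$. The sum over $m$ telescopes to $f-\E f$.\qed

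\subsection{Proof of Proposition \ref{main}}\label{p2}

The following consequence of Proposition~\ref{identity} is also used in Section~\ref{p3}.

\begin{lemma}\label{master}
Let $0<\eps_0\le1/2$, let $t(\eps)=2\eps(1-\eps)$, and let $h$ be as in Lemma~\ref{sparse}(b) for the space $Y$. Then
\[
\|f-\E f\|_p\le C\left(\eps_0R+\frac R{\sqrt n}\int_0^1\frac{h(t)}t\,dt+\frac1n\int_{\eps_0}^{1/2}\E\|V_{t(\eps)}\|\,\frac{d\eps}{\eps^2}\right).
\]
\end{lemma}

\begin{proof}
Fix $\eps$, and write $t=t(\eps)$, $\eta_i=1_A(i)$ and $\zeta_i=\eta_i-\eps$. Put
\[
U_0=\sum_{i<j}x_{ij},\qquad U_1=\sum_{i,j}\zeta_ix_{ij},\qquad U_2=\sum_{i<j}\zeta_i\zeta_jx_{ij}.
\]
The coefficient of $x_{ij}$ is $\eta_i+\eta_j-2\eta_i\eta_j$ in $\Cut_A$ and $\eta_i\eta_j$ in $\In_A$. Expanding,
\begin{align}
\Cut_A&=2\eps(1-\eps)U_0+(1-2\eps)U_1-2U_2,\label{raw}\\
\Cut_A-\frac{2(1-\eps)}\eps\In_A&=-U_1-\frac2\eps U_2.\label{centered}
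\end{align}

We estimate the three sums. Lemma~\ref{sparse}(a), with a single row and density $1$, gives $\|U_0\|\le CnR$. The difference of two independent copies of $\zeta_i$ is a sign of density $t$. Hence Jensen's inequality gives $\E\|U_1\|\le\E\|\sum_{i,j}\theta_ix_{ij}\|$.

For $U_2$ we use the usual decoupling argument (see de la Pe\~na and Gin\'e, 1999). If $I$ is a uniform subset of $[n]$, then $U_2=2\,\E_I\sum_{i\in I,\,j\notin I}\zeta_i\zeta_jx_{ij}$. For fixed $I$, replacing each $\zeta_j$, $j\notin I$, by an independent copy $\zeta'_j$ preserves the law of the inner sum. The new sum is a conditional expectation of $\sum_{i,j}\zeta_i\zeta'_jx_{ij}$. Symmetrizing $\zeta$ and $\zeta'$ in turn, we get $\E\|U_2\|\le2\,\E\|V_t\|$. In particular, by Lemma~\ref{chaos}(a),
\begin{equation}\label{crude}
\E\|U_1\|+\E\|U_2\|\le Ch(t)\sqrt n\,R.
\end{equation}

Now take norms in \eqref{id}, using \eqref{raw} for $\eps<\eps_0$ and \eqref{centered} for $\eps\ge\eps_0$. The operator $\frac{|A|}{|A|+1}J_A$ is a contraction and can be dropped. The term $U_0$ contributes at most $C\eps_0R$. The term $2U_2/\eps$ on $[\eps_0,1/2]$ contributes at most a multiple of the last integral in the statement. Every other occurrence of $U_1$ or $U_2$ has a coefficient of absolute value at most $4$. By \eqref{crude}, and because $h$ is nondecreasing, these terms contribute at most
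\[
\frac{CR}{\sqrt n}\int_0^1\frac{h(2\eps(1-\eps))}{\eps(1-\eps)}\,d\eps\le\frac{4CR}{\sqrt n}\int_0^1\frac{h(t)}t\,dt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (a)]
Take $h(t)=\min(1,nt)$, for which $\int_0^1h(t)\,dt/t=1+\log n$. For $\eps\le1/2$ we have $t(\eps)\le2\eps$, so Lemma~\ref{chaos}(b) gives
\[
\E\|V_{t(\eps)}\|\le C\Big(1+\sqrt{n\eps/\log(1/\eps)}\Big)R.
\]
Treating $\eps\le\sqrt{\eps_0}$ and $\eps>\sqrt{\eps_0}$ separately shows that
\[
\int_{\eps_0}^{1/2}\frac{d\eps}{\eps^{3/2}\sqrt{\log(1/\eps)}}\le\frac C{\sqrt{\eps_0\log(1/\eps_0)}}.
\]
By Lemma~\ref{master} and \eqref{R},
\[
K_p(n;X)\le C\left(\eps_0\sqrt n+1+\log n+\frac1{\eps_0\sqrt n}+\frac1{\sqrt{\eps_0\log(1/\eps_0)}}\right).
\]
Choose $\eps_0=\frac12(n\log n)^{-1/3}$. The first and last terms have order $n^{1/6}(\log n)^{-1/3}$, and the others have smaller order.
\end{proof}

\begin{proof}[Proof of (b)]
By (F3) it is enough to treat $X=\ell_\infty(S_n)$. Let $D=\lfloor n^{2/3}(\log n)^{-1/3}\rfloor$, so that $1\le D\le n$, and define
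\[
f(\pi)=\big(\min\{|\sigma^{-1}\pi|,D\}\big)_{\sigma\in S_n}.
\]
A uniform permutation $\tau$ has $\E|\tau|=n-\sum_{r\le n}1/r\ge n/4$. Looking at the coordinate $\sigma=\pi$, we get, for every $\pi$,
\[
\|f(\pi)-\E f\|_\infty\ge\E\min\{|\tau|,D\}\ge\frac Dn\,\E|\tau|\ge\frac D4.
\]

Let $Z=\sum_{i<j}\delta_{ij}$. For $\tau\in S_n$, let $Z_\tau$ be the sum of the $\delta_{ij}$ over the pairs $i<j$ that lie in a common cycle of $\tau$. Right multiplication by $(i\,j)$ lowers $|\tau|$ by one for these pairs and raises it by one for all others. So, with $\tau=\sigma^{-1}\pi$, the $\sigma$-coordinate of $\sum_{i<j}\delta_{ij}\partial_{ij}f(\pi)$ equals
\[
2Z_\tau-Z\ \text{ if }|\tau|<D,\qquad Z_\tau\ \text{ if }|\tau|=D,\qquad 0\ \text{ if }|\tau|>D.
\]
If $|\tau|=d$, the cycle lengths $l_r$ satisfy $\sum_r(l_r-1)=d$. Hence $Z_\tau$ has $\sum_r\binom{l_r}2\le d^2$ terms. There are at most $n^{2d}$ such permutations.

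Apply Lemma~\ref{max} to $Z$ with $(u,v)=(1,n^2)$, and to each $Z_\tau$ with $|\tau|=d\ge1$ with $(u,v)=(3d\log n,\,d^2)$. This gives
\[
\Big\|\sum_{i<j}\delta_{ij}\partial_{ij}f(\pi)\Big\|_\infty\le\Xi\big(n+2D^{3/2}\sqrt{3\log n}\big)\le Cn\,\Xi.
\]
Thus $\|\nabla f\|_p\le C\sqrt{pn}$, and $K_p(n;X)\ge cD/\sqrt{pn}$.
\end{proof}

\subsection{Proof of Proposition \ref{cotype}}\label{p3}

We first reduce to $p\le2$ by showing that
\begin{equation}\label{extra}
K_p(n;X)\le2K_2(n;X)+p\qquad(p>2).
\end{equation}
The argument combines the one-sided gradient bound of Cordero-Erausquin and Eskenazis (2024) with the moment method of Aida and Stroock (1994).

For real-valued $g$ put $(Mg)^2=\frac1n\sum_{i<j}(\partial_{ij}g)_+^2$. The equality $K_2(n;\mathbb R)=1/\sqrt2$ says that $\operatorname{Var}g\le\E(Mg)^2$. Let $\E f=0$ and $w(\pi)=\|f(\pi)\|$. If $x^*$ is a norming functional for $f(\pi)$, then $\partial_{ij}w(\pi)\le x^*(\partial_{ij}f(\pi))$. Therefore
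\[
(Mw)^2\le\frac1n\,\E_\delta\Big\|\sum_{i<j}\delta_{ij}\partial_{ij}f\Big\|^2,\qquad\text{and so}\qquad\|Mw\|_p\le\|\nabla f\|_p.
\]
The function $u=(w-2\E w)_+$ vanishes with probability at least $1/2$. By convexity, $M(u^{p/2})\le\frac p2u^{p/2-1}Mw$. Hence
\[
\E u^p\le2\operatorname{Var}(u^{p/2})\le\frac{p^2}2\,\|u\|_p^{p-2}\,\|Mw\|_p^2.
\]
It follows that $\|w\|_p\le2\E w+\|u\|_p\le2\|f\|_2+p\|\nabla f\|_p$, which proves \eqref{extra}.

From now on $p\le2$. In every case $Y$ has finite cotype by (F2), so we may choose $h$ with $\int_0^1h(t)\,dt/t\le C_*$.

\medskip\noindent\emph{Part (a).} The space $Y$ has cotype $q\ge6$. Lemmas~\ref{chaos}(c) and~\ref{master} give
\[
K_p(n;X)\le C_*\big(\eps_0\sqrt n+1+n^{-1/q}\eps_0^{1/q-1/2}\big).
\]
For $\eps_0=\frac12n^{-(q+2)/(3q-2)}$, the first and last terms both have order $n^{(q-6)/(6q-4)}$.

\medskip\noindent\emph{Part (b), lattices.} The space $L_p([0,1];X)$ is a Banach lattice of finite cotype. Applying (F4) given the supports of $\theta$ and $\theta'$, we get $\E\|V_t\|\le C_*R$. With $\eps_0=\frac12n^{-1/2}$, each term in Lemma~\ref{master} is at most $C_*R/\sqrt n$.

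\medskip\noindent\emph{Part (b), Schatten classes.} By (F2) and part (a), we may assume $q>6$. For a random element $Z$ of $\mathcal C_q$, write $[Z]=(\E\|Z\|^q)^{1/q}$. The noncommutative Rosenthal inequality (Junge and Xu, 2008) states that independent centered $Z_i$ satisfy
\[
\Big[\sum_iZ_i\Big]\le C_*\max\Big\{\Big(\sum_i[Z_i]^q\Big)^{1/q},\ \Big\|\Big(\sum_i\E Z_i^*Z_i\Big)^{1/2}\Big\|,\ \Big\|\Big(\sum_i\E Z_iZ_i^*\Big)^{1/2}\Big\|\Big\}.
\]
For $Z_i=\theta_iy_i$, Jensen's inequality in $\mathcal C_{q/2}$ bounds each of the last two terms by $\sqrt t\,[\sum_i\delta_iy_i]$. Fix $\pi$, put $y_{ij}=\partial_{ij}f(\pi)$, and apply the inequality first in $i$ and then in $j$:
\[
[V_t(\pi)]\le C_*\,t\Big[\sum_{i,j}\delta_i\delta'_jy_{ij}\Big]+C_*\Big(\sum_j\Big[\sum_i\delta_iy_{ij}\Big]^q\Big)^{1/q}+C_*\Big(\sum_i\Big[\sum_j\theta'_jy_{ij}\Big]^q\Big)^{1/q}.
\]
Let $W(\pi)=\E_\delta\|\sum_{i<j}\delta_{ij}y_{ij}\|$. By (F1) and \eqref{disjoint}, applied to columns and to rows, the last two terms are at most $C_*W(\pi)$. By Kahane's inequality in each family of signs and by \eqref{hadamard}, the first term is at most $C_*tn^{1/2-1/q}W(\pi)$. Taking $L_p$ norms over $\pi$ gives
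\[
\E\|V_t\|_Y\le C_*\big(1+tn^{1/2-1/q}\big)\sqrt n\,\|\nabla f\|_p.
\]
Lemma~\ref{master} with $\eps_0=\frac12n^{-1/2}$ now gives $K_p(n;\mathcal C_q)\le C_*(1+n^{-1/q}\log n)\le C_*$.\qed

\subsection{Proof of Proposition \ref{subsets}}\label{p4}

\emph{Parts (a) and (b).} Regard $f$ as an element of $Y$. Then $\rho(\sigma)f$ depends only on the set $\sigma([k])$. Call $|\sigma([k])\setminus[k]|$ the \emph{level} of $\sigma$. Let $Q_m\in Y$ be the average of $\rho(\sigma)f$ over level $m$, and let $\Lambda$ be the level of a uniform permutation. Since $Q_0=f$ and $\E f=\sum_m\Pr(\Lambda=m)Q_m$,
\begin{equation}\label{tel}
f-\E f=\sum_{m=0}^{k-1}\Pr(\Lambda>m)\,(Q_m-Q_{m+1}).
\end{equation}
The vector $Q_0-Q_1$ is the average of the $x_{ij}$ with $i\le k<j$. By Lemma~\ref{sparse}(a), its norm is at most $CR/\sqrt{k(n-k)}\le CR/\sqrt n$.

Let $1\le m\le k-1$, and put $\eps=m/k$, $t=2\eps(1-\eps)$ and $N=n-k-m\ge1$. For $\sigma$ uniform on level $m$, let
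\[
A=\{i\le k:\sigma(i)>k\},\qquad B=\{j>k:\sigma(j)>k\}.
\]
The law of $\sigma$ is invariant under multiplication on either side by the stabilizer of $[k]$. Right invariance shows that $A$ and $B$ are independent uniform sets of sizes $m$ and $N$. For $j\in B$, the permutation $\sigma\,(i\,j)$ has level $m$ if $i\in A$ and level $m+1$ if $i\in[k]\setminus A$. Left multiplication leaves $A$ and $B$ unchanged. So, given $A$ and $B$, the image of $[k]$ under $\sigma\,(i\,j)$ is uniform among the sets of that level. Thus $\E[\rho(\sigma)x_{ij}\mid A,B]$ is $0$ in the first case and $Q_m-Q_{m+1}$ in the second. Hence
\begin{equation}\label{step}
Q_m-Q_{m+1}=\frac2{ktN}\,\E\Big[\rho(\sigma)\sum_{i\le k}\big(\eps-1_A(i)\big)\sum_{j\in B}x_{ij}\Big].
\end{equation}

Next we replace $A$ by a Bernoulli set. Let $m'$ be an independent binomial $(k,\eps)$ variable. Obtain $A'\subseteq[k]$ from $A$ by adding or deleting uniformly chosen elements until its size is $m'$. The indicators $\eta_i=1_{A'}(i)$ are independent Bernoulli$(\eps)$ variables. Since $\E(m'-m)_+=\E(m-m')_+$,
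\[
\E[\eta_i-\eps\mid A]=\kappa\,\big(1_A(i)-\eps\big),\qquad
\kappa=1-\frac{\E|m'-m|}{2k\eps(1-\eps)}\ge1-\frac1{2\sqrt{k\eps(1-\eps)}}>\frac14,
\]
where we used $k\eps(1-\eps)\ge1/2$. Jensen's inequality and symmetrization now turn \eqref{step} into
\[
\|Q_m-Q_{m+1}\|\le\frac8{ktN}\,\E\Big\|\sum_{i\le k}\theta_i\sum_{j\in B}x_{ij}\Big\|.
\]

We also have $\Pr(\Lambda>m)\le8N/n$. This is trivial if $N\ge n/8$. Otherwise $m>3n/8$. The hypergeometric variable $\Lambda$ has mean at most $n/4$ and variance at most $n/8$, so Chebyshev's inequality gives $\Pr(\Lambda>m)\le8/n$.

Since $t\ge1/k$, we have $\log(e/t)\le n$. Lemma~\ref{sparse} therefore gives
\[
\Pr(\Lambda>m)\,\|Q_m-Q_{m+1}\|\le\frac{CR}{\sqrt n}\cdot\frac1{kt}\min\Big\{\frac1{\sqrt{\log(e/t)}},\ h(t)\Big\}.
\]
With $r=\min(m,k-m)$ we have $r\le kt\le2r$. Summing over dyadic ranges of $r$ shows that
\[
\sum_{1\le r\le k/2}\frac1{r\sqrt{\log(ek/(2r))}}\le C\sqrt{\log(ek)},\qquad
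\sum_{1\le r\le k/2}\frac{(r/k)^{1/q}}r\le Cq.
\]
Together with \eqref{tel} and \eqref{R}, the first estimate proves (a). The second proves (b), with $q$ the cotype of $Y$ given by (F2).

\medskip\noindent\emph{Part (c).} By (F3) we may take $X$ to be $\ell_\infty$ indexed by the $k$-subsets $y$ of $[n]$. Let
\[
L=\log(ek),\qquad a_d=\frac1{\sqrt k+d\sqrt L},\qquad\phi(d)=\sum_{r=1}^da_r,\qquad f(x)=\big(\phi(|x\setminus y|)\big)_y.
\]
The function $\phi$ is concave with $\phi(0)=0$, and $\E\Lambda\ge k/2$. The coordinate $y=x$ therefore gives
\[
\|f(x)-\E f\|_\infty\ge\E\phi(\Lambda)\ge\frac{\phi(k)}2\ge\frac1{2\sqrt L}\sum_{r=1}^k\frac1{\sqrt k+r}\ge c\sqrt L.
\]

Fix $x$, and write $Z(A,B)=\sum_{i\in A,\,j\in B}\delta_{ij}$. Given $y$, put $A=x\setminus y$, $B=y\setminus x$ and $d=|A|=|B|$. Swapping $i\in x$ with $j\notin x$ changes $d$ by $1-1_A(i)-1_B(j)$. So the $y$-coordinate of the Rademacher sum of differences is
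\begin{equation}\label{coord}
a_dZ(A,B)-a_{d+1}\big\{Z(x,x^c)-Z(A,x^c)-Z(x,B)+Z(A,B)\big\}.
\end{equation}
Apply Lemma~\ref{max} to the following sums, over all $d\ge1$ and all $A\subseteq x$ and $B\subseteq x^c$ of size $d$:
\[
\begin{array}{c|cccc}
 & Z(x,x^c) & Z(A,x^c) & Z(x,B) & Z(A,B)\\ \hline
u & 1 & dL & d\log(en) & 2d\log(en)\\
v & kn & dn & dk & d^2
\end{array}
\]
Since $d\le k$ and $k\log(en)\le nL$, each of the last three sums is at most $\Xi\,d\sqrt{2nL}$ in absolute value. Hence \eqref{coord} is at most
\[
C\,\Xi\sqrt n\,a_d\big(\sqrt k+d\sqrt L\big)=C\,\Xi\sqrt n
\]
in absolute value, for every $y$. Thus $\|\nabla f\|_p\le C\sqrt p$, and $K_p(n,k;X)\ge c\sqrt{L/p}$.\qed

\end{document}
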